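\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\cfrak}{\mathfrak{c}}
\newcommand{\dfrak}{\mathfrak{d}}
\newcommand{\sfrak}{\mathfrak{s}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lev}{\mathbb{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Lay}{\mathsf{L}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
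\newtheorem{question}[theorem]{Question}

\title{Bounding, splitting and almost disjointness\\ in every admissible order, without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We build ccc posets from idempotent ultrafilters that are computed by recursion along templates. As an application we show, relative to ZFC alone, that $\sfrak$, $\bfrak$ and $\afrak$ can take any uncountable regular values with $\aleph_2\leq\bfrak\leq\afrak$. In particular $\bfrak<\afrak<\sfrak$ is consistent, which answers a question of Brendle and Fischer.
\end{abstract}

\section{Introduction}

The only inequality provable in ZFC between two of the bounding number $\bfrak$, the splitting number $\sfrak$ and the almost disjointness number $\afrak$ is $\bfrak\leq\afrak$. The first models of $\bfrak<\sfrak$ and of $\bfrak<\afrak$, due to Shelah \cite{Sh84}, have continuum $\aleph_2$, so they cannot separate all three. Two techniques are available for larger continuum. Shelah \cite{Sh04} increased $\afrak$ beyond the dominating number $\dfrak$, either by ultrapowers modulo a measurable cardinal, or by an isomorphism-of-names argument for an iteration along a template (see also \cite{Br21}). Brendle and Fischer \cite{BF} used the matrix iterations of Blass and Shelah \cite{BS} to obtain $\bfrak=\afrak<\sfrak$ with arbitrary regular values and, above a measurable cardinal, $\bfrak<\afrak=\sfrak$. There are three ways in which the three invariants could be pairwise different.

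\begin{problem}[{\cite[Problem 1.1]{Me}; (1) and (2) come from \cite{BF}}]\label{Prob}
Can the following hold with prescribed uncountable regular values?
\begin{center}
(1) $\bfrak<\afrak<\sfrak$,\qquad (2) $\bfrak<\sfrak<\afrak$,\qquad (3) $\sfrak<\bfrak<\afrak$.
\end{center}
\end{problem}

The main theorem of Mej\'ia \cite{Me} gives (3) when a measurable cardinal of the ground model lies between the values of $\sfrak$ and $\bfrak$. Fischer and Mej\'ia \cite{FM} removed the measurable cardinal. Raghavan and Shelah announced a model of (2) obtained from a supercompact cardinal, and (1) is listed as open, even with large cardinals, in \cite[Sect.~7]{FFMM}. Our main result puts no restriction on the relative position of $\sfrak$ and $\afrak$, and it uses no large cardinals.

\begin{theorem}\label{Main}
Assume $V=L$. Let $\mu,\lambda,\theta$ be regular cardinals with $\aleph_3\leq\mu\leq\lambda$ and $\mu\leq\theta$. There are a $\sigma$-closed $\aleph_3$-cc poset $\Q$, which collapses $\aleph_2$, and a ccc poset in $V^{\Q}$ forcing
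\[\bfrak=\mu,\qquad \afrak=\lambda,\qquad \sfrak=\dfrak=\theta,\qquad \cfrak=\max\{\lambda,\theta\}.\]
\end{theorem}

As $\aleph_3$ becomes $\aleph_2$, the value of $\bfrak$ can be any regular cardinal $\geq\aleph_2$ of the extension. For instance, we get a model of $\bfrak=\aleph_2<\afrak=\aleph_3<\sfrak=\aleph_4$. For uncountable regular $\theta<\mu$, models of $\sfrak=\theta$, $\bfrak=\mu$ and $\afrak=\lambda$ are known: see \cite{FM} for regular $\lambda>\mu$, and \cite[Sect.~1]{Me} for $\lambda=\mu$. This gives the following.

\begin{corollary}\label{Cor}
Let $\theta,\mu,\lambda$ be uncountable regular cardinals with $\aleph_2\leq\mu\leq\lambda$. Relative to $\mathrm{ZFC}$, it is consistent that $\sfrak=\theta$, $\bfrak=\mu$ and $\afrak=\lambda$.
\end{corollary}

So Problem \ref{Prob} has a positive answer whenever the value of $\bfrak$ is at least $\aleph_2$. We do not settle the case $\bfrak=\aleph_1<\afrak$.

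To get $\bfrak<\sfrak$ one usually diagonalizes ultrafilters over large intermediate models. The choices that go into these ultrafilters destroy the symmetry on which an isomorphism-of-names argument depends. We therefore do not iterate posets. Our poset is defined from a coherent system of idempotent ultrafilters, and it is this system that is computed along templates. The computation uses algebraic operations that commute with all homomorphisms, and its few remaining parameters are added by $\Q$, homogeneously. The resulting symmetry gives $\afrak\geq\lambda$. When $\lambda<\theta$ we also need a mad family of size $\lambda$. It is not added generically, but is constructed in the final model with the help of a Kurepa family.

Several ideas are borrowed. Averaging an $\omega_1$-sequence of isomorphic names along a template is due to Shelah \cite{Sh04}. The way in which unsplit reals are fitted inside the long intervals of unbounded reals is modelled on \cite{BS,BF}. Topologies defined by idempotent ultrafilters are classical, see \cite{HS}. Lemma \ref{Ops} imitates the implicit operations of finite semigroup theory, and Lemma \ref{ccc} adapts the fact that minimal flows of amenable groups are ccc.

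Section \ref{SecPre} contains the algebraic tools and the general form of our posets. Templates are introduced in Section \ref{SecTemp}, and the recursion along them is carried out in Section \ref{SecIt}. In Section \ref{SecPres} we compute $\bfrak$, $\sfrak$ and $\dfrak$. The mad family is constructed in Section \ref{SecMad}, and Theorem \ref{Main} is proved in Section \ref{SecMain}. Section \ref{SecQ} lists some questions.

\section{Preliminaries}\label{SecPre}

\subsection{Cardinal invariants and Kurepa families}

For the cardinal invariants, and for the inequalities $\bfrak\leq\afrak$ and $\sfrak\leq\dfrak$, see \cite{Bl}. A family $\mathcal N$ of countable subsets of a set $S$ is a \emph{cofinal Kurepa family} if, for every countable $X\subseteq S$, some member of $\mathcal N$ contains $X$ and $\{N\cap X:N\in\mathcal N\}$ is countable. From $V=L$ we only use GCH and the following.

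\begin{theorem}[Todorcevic, see {\cite[Sect.~7.6]{To}}]\label{Kur}
If $V=L$, every infinite set carries a cofinal Kurepa family.
\end{theorem}

Throughout, the ground model is $L$, the cardinals $\mu,\lambda,\theta$ are as in Theorem \ref{Main}, and $\U$ is a fixed non-principal ultrafilter on $\omega$. For each ordinal $\xi$ of cofinality $\omega$ we fix an increasing cofinal sequence $\langle\xi[n]\rangle_{n<\omega}$, its \emph{ladder}.

\subsection{Semigroups of ultrafilters}

For an ultrafilter $p$, $\forall^p s$ means ``for $p$-almost every $s$'', and we write ``a.e.'' when $p$ is understood. If $W$ is a countable abelian group, the space $\beta W$ of ultrafilters on $W$ is a semigroup under
\[A\in p+q\iff\forall^ps\,\forall^qt\ (s+t\in A).\]
The maps $p\mapsto p+q$ are continuous, that is, $\beta W$ is a compact right topological semigroup. A group homomorphism extends to a continuous homomorphism of these semigroups, denoted by the same symbol. We write $\langle x,y\rangle$ for the smallest closed subsemigroup containing $x$ and $y$, and likewise $\langle x\rangle$.

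Idempotents are ordered by $e'\leq e$ iff $e+e'=e'+e=e'$. The following holds in any compact right topological semigroup $S$ (see \cite[Ch.~1 and 2]{HS}). There are idempotents, and there is a minimal one below each idempotent. The intersection of a left ideal with a right ideal contains a minimal idempotent. If $e$ is a minimal idempotent, then $e\in S+q+e$ for all $q\in S$. Continuous surjective homomorphisms send minimal idempotents to minimal idempotents.

\begin{lemma}\label{Ops}
There are operations $\iota(x),\iota'(x)\in\langle x\rangle$ and $\varepsilon(x,y),\delta(x,y)\in\langle x,y\rangle$, defined on $\beta W$ for all countable abelian groups $W$, which commute with all group homomorphisms and satisfy the following.
\begin{enumerate}[(a)]
\item $\iota(x)$ is idempotent and $\iota(x)=\iota'(x)+x\in x+\langle x\rangle$.
\item $\varepsilon=\varepsilon(x,y)$ is an idempotent in $(y+\langle x,y\rangle)\cap(\langle x,y\rangle+y)$. Moreover, $\delta=\delta(x,y)$ belongs to $\varepsilon+\langle x,y\rangle+y$, and $\delta+x+\varepsilon=\varepsilon$.
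\end{enumerate}
\end{lemma}
\begin{proof}
Take the product of the semigroups $\beta W$ over all triples $(W,x,y)$, where the underlying set of $W$ is contained in $\omega$ and $x,y\in\beta W$. Let $\mathbf x,\mathbf y$ be the points whose components at $(W,x,y)$ are $x$ and $y$, and let $S=\langle\mathbf x,\mathbf y\rangle$. A point of the product is a binary operation. The operations that commute with all homomorphisms and take values in $\langle x,y\rangle$ form a closed subsemigroup, which therefore contains $S$. Choose a minimal idempotent $\varepsilon$ of $S$ in $(\mathbf y+S)\cap(S+\mathbf y)$, choose $a\in S$ with $a+\mathbf y+\mathbf x+\varepsilon=\varepsilon$, and put $\delta=\varepsilon+a+\mathbf y$. For (a), use one generator and take an idempotent in $(\mathbf x+S)\cap(S+\mathbf x)$.
\end{proof}

\subsection{Forcing with a system of idempotents}

For a set $J$, let $\Gamma_J$ be the group of finite subsets of $J\times\omega$ under symmetric difference. A pair $(i,k)\in s$ is an \emph{entry} of $s$, with \emph{coordinate} $i$ and \emph{position} $k$. For $J\subseteq J'$, \emph{restriction} is the homomorphism $\Gamma_{J'}\to\Gamma_J$ that erases the entries with coordinates outside $J$. An ultrafilter on $\Gamma_J$ is \emph{escaping} if, for each $i\in J$, almost every $s$ has no entry with coordinate $i$. The escaping ultrafilters form a closed subsemigroup $\mathrm{Esc}_J$, and restriction maps $\mathrm{Esc}_{J'}$ onto $\mathrm{Esc}_J$.

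Fix a set $I$. A \emph{coherent system} is a family of idempotents $e_J\in\beta\Gamma_J$, for countable $J\subseteq I$, such that $e_{J'}$ restricts to $e_J$ whenever $J\subseteq J'$. For $O\subseteq\Gamma_J$ put
\[\widetilde O=\{s\in\Gamma_J:\forall^{e_J}t\ (s+t\in O)\}.\]
Call $O$ \emph{open} if $O\subseteq\widetilde O$, and \emph{harmonic} if $O=\widetilde O$. As $e_J$ is idempotent, $O\mapsto\widetilde O$ is a Boolean retraction of $\mathcal P(\Gamma_J)$ onto the algebra $\B_J$ of harmonic sets. So $\B_J$ is complete, and its finite operations are the set-theoretic ones. Identify a subset of $\Gamma_J$ with its preimage in $\Gamma_I$. Then $\B_J\subseteq\B_{J'}$ for $J\subseteq J'$, and we force with the non-empty members of $\B=\bigcup_J\B_J$.

\begin{lemma}\label{Harm}
\begin{enumerate}[(a)]
\item $\B_J$ is a regular subalgebra of $\B$.
\item If $O$ is open and $s\in O$, then $\widetilde O$ is a condition containing $s$, and it is stronger than every harmonic superset of $O$.
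\item If $D$ is the union of a maximal antichain of $\B_J$, then $\widetilde D=\Gamma_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(b) is clear. In (c), $\widetilde D$ is a harmonic set containing each member of the antichain. For (a), let $O\in\B_{J'}$ be non-empty and let $O_0\subseteq\Gamma_J$ be its image under restriction, which is open. If $O_1\in\B_J$ and $s\in O_1\subseteq\widetilde{O_0}$, then $s+t\in O_1\cap O_0$ for a.e.\ $t$, so $O_1$ meets $O$. Thus $\widetilde{O_0}$ is a reduction of $O$.
\end{proof}

\begin{lemma}\label{ccc}
Assume that for each $J$ there is a minimal idempotent $r$ of $\mathrm{Esc}_J$ with $r+e_J=e_J$. Then $\B$ is ccc.
\end{lemma}
\begin{proof}
Let $s\in O\in\B_J$. We claim that there are finite $U\subseteq\Gamma_J$ and $E\subseteq J$ such that, whenever $w$ has no coordinates in $E$, $u+w\in O$ for some $u\in U$. Otherwise, by compactness, there is $q\in\mathrm{Esc}_J$ such that $O\notin u+q$ for all $u\in\Gamma_J$, and hence for all $u\in\beta\Gamma_J$. Choose $v$ with $v+q+r=r$. Then $v+q+e_J=v+q+r+e_J=e_J$, so $O\in s+v+q+e_J$. Since $O$ is harmonic, $O\in s+v+q$, a contradiction.

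Now take conditions $O_\xi$ ($\xi<\omega_1$) with such sets $U_\xi,E_\xi$, and enlarge $E_\xi$ to contain all coordinates of members of $U_\xi$. We may assume that the $E_\xi$ form a $\Delta$-system with root $E$, and that $n=|U_\xi|$ and $\{u{\restriction}E:u\in U_\xi\}$ do not depend on $\xi$. Fix more than $n4^n$, but finitely many, indices $\xi$. Let $G$ be the finite group generated by the corresponding $u{\restriction}E$ and $u{\restriction}(E_\xi\smallsetminus E)$ for $u\in U_\xi$. For each of these $\xi$, the members of $G$ without coordinates in $E_\xi$ form a subgroup of index at most $4^n$. Hence $|O_\xi\cap G|\geq|G|/(n4^n)$, and two of these conditions meet.
\end{proof}

In this situation every real has a $\B_J$-name for some countable $J$. A name $Z$ for a subset of $\omega$ is identified with the sequence of Boolean values $[\![k\in Z]\!]$, and we put
\[Z(s)=\{k<\omega:s\in[\![k\in Z]\!]\}.\]
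By Lemma \ref{Harm}(c), if the $\B_J$-name $Z$ is forced to be infinite, then
\begin{equation}\label{Inf}
\forall s\ \forall n\ \forall^{e_J}t\quad Z(s+t)\not\subseteq n.
\end{equation}

\subsection{The preparatory forcing}

Let $I$ be uncountable. A condition of $\Q=\Q_I$ is a triple $(J,r,\E)$, where $J\subseteq I$ is countable (the \emph{domain}), $r$ is a minimal idempotent of $\mathrm{Esc}_J$, and $\E$ is a \emph{fine} ultrafilter on $[J]^{<\omega}$, that is, $\forall^{\E}E\,(i\in E)$ for each $i\in J$. A condition extends another one if it restricts to it, where $\E$ is restricted through $E\mapsto E\cap J$. Any restriction of a condition is a condition.

\begin{lemma}\label{Prep}
$\Q$ is $\sigma$-closed and $\aleph_3$-cc, and it collapses $\aleph_2$. Every condition extends to any larger countable domain.
\end{lemma}
\begin{proof}
Consider two conditions that agree on the intersection of their domains, or a decreasing $\omega$-sequence of conditions, and let $J$ be the union of the domains. The preimages of the sets in the given idempotents have the finite intersection property. (For two conditions, the projections of two large sets to the common domain are large, so they meet.) Hence the ultrafilters on $\Gamma_J$ that restrict to all the given idempotents form a non-empty closed subsemigroup of $\mathrm{Esc}_J$. Take an idempotent in it, and a minimal idempotent $r$ of $\mathrm{Esc}_J$ below that one. The restrictions of $r$ lie below the given minimal idempotents, so they equal them. The fine ultrafilters are amalgamated by the same intersection property.

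This proves $\sigma$-closure and the last assertion. There are at most $\aleph_2$ conditions with a given domain, so the $\Delta$-system lemma gives the chain condition. Finally, fix $\omega_1$ many disjoint copies of $\omega$ in $I$. By density, each of the $\aleph_2$ many fine ultrafilters on $[\omega]^{<\omega}$ of the ground model appears in the generic on one of these copies.
\end{proof}

\section{Templates}\label{SecTemp}

\begin{definition}
\emph{Rows} are defined inductively. A row is a countable well-order of \emph{main nodes}, which is empty or has a last element, with the following additional data.
\begin{enumerate}[(1)]
\item Each limit main node $\nu$ has a ladder: an increasing sequence $\nu[n]$ of main nodes, cofinal below $\nu$ and defined for all large $n<\omega$.
\item Each main node has a countable linearly ordered set, possibly empty, of previously constructed non-empty rows, its \emph{subrows}.
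\end{enumerate}
The \emph{nodes} of a row are its main nodes and the nodes of its subrows, all regarded as distinct. They are linearly ordered by putting the subrows of $\nu$, in their order, immediately before $\nu$. Isomorphisms preserve all this structure, including $\nu[n]$ for all large $n$.
\end{definition}

A \emph{scheme} on a row consists of a compact Hausdorff space of \emph{states}, a map $\cl$ on it with $\cl\circ\cl=\cl$, whose fixed points are called \emph{stable}, and maps $\inn_\nu,\out_\nu$ from stable states to stable states, for each node $\nu$. None of these maps needs to be continuous. A node is \emph{trivial} if both of its maps are the identity.

\begin{definition}\label{DefPhi}
Fix a scheme, and a fine ultrafilter $\E$ on the finite subsets of a set that contains all nodes. We define a map $\Phi_R$ on stable states by recursion. For empty $R$ it is the identity. If $\nu$ is the last node of $R$, then
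\begin{equation}\label{Phi}
\Phi_R(x)=\out_\nu\Big(\cl\Big(\lim_{n\to\U}\,\lim_{E\to\E}\ \inn_\nu\,\Phi_{R_k}\cdots\Phi_{R_1}\Phi_{R_0}(x)\Big)\Big).
\end{equation}
Here $R_1<\dots<R_k$ are those subrows of $\nu$ whose last node is in $E$. The row $R_0$ is the initial segment of $R$ that ends at $\nu[n]$ if $\nu$ is a limit, ends at the preceding main node if $\nu$ is a successor, and is empty if $\nu$ is the first main node.
\end{definition}

Each part of the next lemma follows directly by induction from \eqref{Phi}.

\begin{lemma}\label{RowFacts}
\begin{enumerate}[(a)]
\item A continuous map between the state spaces of two schemes that commutes with $\cl$ and with all $\inn_\nu,\out_\nu$ commutes with $\Phi_R$.
\item If all nodes of $R$ are trivial, $\Phi_R$ is the identity.
\item If $R$ is a row $R'$ followed by a row $R''$, then $\Phi_R=\Phi_{R''}\Phi_{R'}$.
\end{enumerate}
\end{lemma}

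\begin{definition}
For regular $\kappa>\omega_1$, the \emph{template} $\T(\kappa)$ is the following uncountable analogue of a row. Its main nodes are the ordinals below $\kappa$, with their fixed ladders at cofinality $\omega$. The node $0$ has no subrows. Every other main node has a linearly ordered set of $\lambda$ subrows which is \emph{saturated}: if $\mathcal A<\mathcal A'$ are sets of fewer than $\lambda$ of these subrows, then every non-empty row is isomorphic to one of the subrows strictly between $\mathcal A$ and $\mathcal A'$.

A set $Y\subseteq\T(\kappa)$ is \emph{closed} if it consists of countably many main nodes and countably many entire subrows of these, and if, whenever $\xi$ is a limit of main nodes of $Y$, both $\xi$ and a tail of its ladder belong to $Y$.
\end{definition}

Saturation can be arranged because $\lambda^{<\lambda}=\lambda$ and there are only $\aleph_1$ isomorphism types of rows. A closed set is a row in the obvious way.

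\begin{lemma}\label{Closed}
\begin{enumerate}[(a)]
\item Finite unions of closed sets are closed, and every countable subset of $\T(\kappa)$ is contained in a closed set.
\item If $Y\subseteq Y'$ are closed and the nodes of $Y'\smallsetminus Y$ are trivial, then $\Phi_{Y'}=\Phi_Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Unions are clear. We show by induction on $\xi$ that a countable $X\subseteq\xi+1$ is contained in a closed subset of $\xi+1$. If $\xi$ is not a limit point of $X$, apply the induction hypothesis to $X\cap\xi$ and add $\xi$. Otherwise take closed $Y_n\subseteq\xi[n]+1$ containing $(X\cap\xi[n])\cup\{\xi[n]\}$, and use $\{\xi\}\cup Y_0\cup\bigcup_n\big(Y_{n+1}\smallsetminus(\xi[n]+1)\big)$.

(b) By induction on the main node $\nu\in Y'$, the parts of $Y'$ and of $Y$ up to $\nu$ have the same operator. Subrows outside $Y$ can be ignored by Lemma \ref{RowFacts}(b). If $\nu$ is a limit of main nodes of $Y$, both sides use the same ladder. Otherwise, $\Phi_{R_0}$ equals, for all large $n$, the operator of the row formed by the main nodes of $Y$ below $\nu$. If moreover $\nu\notin Y$, then \eqref{Phi} returns this operator.
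\end{proof}

A bijection between the nodes of two rows is an \emph{equivalence} if, whenever a scheme and $\E$ are transported along it, the two rows have the same operator $\Phi$.

\begin{lemma}[Averages]\label{Aver}
Let $Y_i\subseteq\T(\kappa)$ be closed and $f_i:Y_0\to Y_i$ isomorphisms, for $i<\omega_1$. Assume that, for all $x,x'\in Y_0$, the relation ($<$, $=$ or $>$) between $f_i(x)$ and $f_j(x')$ is the same for all $i<j$. Let $X\subseteq\T(\kappa)$ have size $<\lambda$. Then there is an injection $f:Y_0\to\T(\kappa)$ such that each closed $Y\subseteq X$ is contained in a closed $Y^+$ with the following properties: $Y^+\cup f[Y_0]$ is closed and, for all large $i$,
\[\mathrm{id}_{Y^+}\cup(f\circ f_i^{-1}):\ Y^+\cup Y_i\to Y^+\cup f[Y_0]\]
is an equivalence.
\end{lemma}
\begin{proof}
Each sequence $\langle f_i(x)\rangle_{i<\omega_1}$ is either constant or strictly monotone, and in the second case we say that $x$ \emph{moves}. Subrows are countable, so either all or none of the nodes of a subrow of $Y_0$ move. If a main node $x$ moves, then $f_i(x)$ increases to an ordinal $\xi(x)<\kappa$ of cofinality $\omega_1$. Let $\Delta$ be a closed set containing $0$, all constant values and all $\xi(x)$. We may assume $\Delta\subseteq X$, and we put $Y^+=Y\cup\Delta$.

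Let $G_\xi$ consist of the moving main nodes $x$ with $\xi(x)=\xi$, together with their subrows. For large $i$, the main nodes in $f_i[G_\xi]$ are exactly those of $Y^+\cup Y_i$ that lie strictly between $\xi$ and the last main node of $Y^+$ below $\xi$. As $Y_i$ is closed and $\mathrm{cf}(\xi)=\omega_1$, they have a maximum. So $G_\xi$ is a row.

If $x$ does not move, let $f(x)$ be its constant value. Next consider a main node with constant value $\alpha$. For each of its moving subrows $R$, the position of $f_i[R]$ relative to any fixed subrow of $\alpha$ is eventually constant. By saturation, we can map these countably many $R$ isomorphically, preserving their mutual order, onto subrows of $\alpha$ that are disjoint from $X$ and have these eventual positions relative to all subrows meeting $X$. Finally, map each non-empty $G_\xi$ isomorphically onto a subrow of $\xi$ lying below all subrows of $\xi$ that meet $X$ or were just chosen.

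For large $i$, the only difference between the rows $Y^+\cup Y_i$ and $Y^+\cup f[Y_0]$ is that each $G_\xi$ is a segment of main nodes immediately preceding $\xi$ in the first, and is the lowest subrow of $\xi$ in the second. A main node of $Y^+$ is a limit in either row iff it is a limit in $Y^+$, and then a tail of its ladder is in $Y^+$. By Lemma \ref{RowFacts}(c) and fineness of $\E$, induction on the main nodes of $Y^+$ shows that the operators agree.
\end{proof}

\section{Iterations along templates}\label{SecIt}

Let $\Lambda$ and $C$ be disjoint copies of $\T(\mu)$ and $\T(\theta)$. Nodes of $C$ are called \emph{columns}, and the main nodes of $C$ are identified with the ordinals below $\theta$. A \emph{level} is a triple $(\nu,\gamma,\pm)$ with $\nu\in\Lambda$ and $\gamma<\omega_1$. We call $\gamma$ its \emph{type}, and the levels with a given $\nu$ form the \emph{tower} of $\nu$. The set $\Lev$ of levels is ordered first by $\nu$. Inside a tower, the levels $(\nu,\gamma,-)$ come first, by decreasing $\gamma$, followed by the levels $(\nu,\gamma,+)$, by increasing $\gamma$. The set of coordinates is
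\[I=\{*\}\cup\Lambda\cup C\cup(\Lev\times C).\]

A \emph{support} is a triple $Y=(\Lambda_Y,C_Y,\tau_Y)$, where $\Lambda_Y\subseteq\Lambda$ and $C_Y\subseteq C$ are closed, $0\in\Lambda_Y$, $\omega\subseteq C_Y$ and $2\leq\tau_Y<\omega_1$. Supports are directed under componentwise inclusion. Let $\Lev_Y$ be the set of levels with node in $\Lambda_Y$ and type $<\tau_Y$, and let $J_Y=\{*\}\cup\Lambda_Y\cup C_Y\cup(\Lev_Y\times C_Y)$. Note that $\Lev_Y$ meets each tower in an interval.

Fix a support $Y$ and a condition $(J_Y,r,\E)\in\Q$. We are going to compute an idempotent $e_Y\in\beta\Gamma_{J_Y}$. The computation takes place in $W_Y=\Gamma_{J_Y}\times\Gamma_{J_Y}$. The two components of $w\in W_Y$ are its \emph{signal} and its \emph{noise}, and $\sigma(w)\in\Gamma_{J_Y}$ is their sum. We regard $r$ as an ultrafilter on $\{0\}\times\Gamma_{J_Y}$. A \emph{letter} of $w$ is a number $k$ such that $(*,k)$ is in the signal. For a column $z$, a \emph{$z$-letter} is a $k$ such that $(z,k)$ is in the signal. For $B\subseteq C_Y$, let $\pi_B$ erase, in both components, the entries whose coordinate is in $C_Y\smallsetminus B$. Coordinates in $\Lev\times C$ are not affected by $\pi_B$.

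\subsection{Stabilization}

Given $p\in\beta W_Y$, we define a scheme on $C_Y$. A state is a triple $(B,u,y)\in2^{C_Y}\times\beta W_Y\times\beta W_Y$. With $r_B=\pi_Br$, put
\begin{gather*}
\bar y=\iota(r_B+y),\qquad \bar u=\iota'(r_B+y)+r_B+u,\qquad x=\bar u+\pi_Bp,\\
\cl(B,u,y)=\big(B,\ \delta(x,\bar y)+\bar u,\ \varepsilon(x,\bar y)\big).
\end{gather*}
By Lemma \ref{Ops}, every value $(B,u,y)$ of $\cl$ satisfies
\begin{equation}\label{Stable}
y+y=y,\qquad r_B+y=y,\qquad y+u=u,\qquad u+\pi_Bp+y=y.
\end{equation}
Conversely, \eqref{Stable} gives $\bar y=y$, $\bar u=u$ and $x+y=y$. Then $\langle x,y\rangle+y=\{y\}$, so $\varepsilon(x,y)=\delta(x,y)=y$ and $\cl$ fixes the state. Hence $\cl\circ\cl=\cl$. Let $\inn_z$ be the identity and $\out_z(B,u,y)=\cl(B\cup\{z\},u,y)$.

\begin{definition}
$\St(p)$ is the third component of $\Phi_{C_Y}(\cl(\varnothing,0,0))$. For $B\subseteq C_Y$, a superscript $B$ on $\St$ or $\Phi$ indicates that the nodes outside $B$ have been made trivial.
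\end{definition}

The operator $\Phi_R$ adds the nodes of $R$ to the first component of a state. All states $(B,u,y)$ in the computation satisfy $\pi_Bu=u$ and $\pi_By=y$. The definition also makes sense if coordinates are added to or removed from a factor of $W_Y$, with $r$ restricted accordingly.

\begin{lemma}\label{StLem}
\begin{enumerate}[(a)]
\item $\St(p)$ is idempotent, $r+\St(p)=\St(p)$ and $\St(p)=u+p+\St(p)$ for some $u$. Both $u$ and $\St(p)$ lie in the closed semigroup generated by $0$ and all $\pi_Bp$, $\pi_Br$.
\item $\St$ commutes with any group homomorphism that preserves $r$ and commutes with all $\pi_B$.
\item $\pi_B\St(p)=\St^B(p)$.
\item $\St(\St(p))=\St(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) follows from \eqref{Stable} and the construction. Lemmas \ref{Ops} and \ref{RowFacts}(a) give (b). Applied to the map $(B',u,y)\mapsto(B'\cap B,\pi_Bu,\pi_By)$, they also give (c).

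(d) Let $e=\St(p)$, and let $\mathbf s(B)$ be the final state in the computation of $\St^B(p)$. We claim that if, in the computation of $e$, $\Phi_R$ is applied to a state $\mathbf s$ with first component $B$, then $\Phi_R^{B'}(\mathbf s)=\mathbf s(B\cup B')$ for every set $B'$ of nodes of $R$. This holds for the outermost application. Assume it for $R$, and let $R_0,\dots,R_k$ be as in \eqref{Phi} for some $(n,E)$. Let $B'\subseteq R_j$ and $B''=R_0\cup\dots\cup R_{j-1}\cup B'$. By Lemma \ref{RowFacts}(b),(c), almost all terms of the limit defining $\Phi_R^{B''}(\mathbf s)$ equal $\Phi^{B'}_{R_j}\Phi_{R_{j-1}}\cdots\Phi_{R_0}(\mathbf s)$. So this state is $\mathbf s(B\cup B'')$, which is the claim for $R_j$.

Apply the claim with $B'$ empty, with $B'=R$, and with $B'$ equal to $R$ without its last node. By (c), each stable state $(B,u,y)$ in the computation of $e$ has $y=\pi_Be$.

We now show by induction that the corresponding stable state in the computation of $\St(e)$ is $(B,\pi_Be,\pi_Be)$. Suppose that $\cl$ is applied to $(B,u,y)$ in the first computation. By the induction hypothesis, it is applied to $(B,y,y)$ in the second one. So $\bar y$ is the same in both, and $\bar u=\bar y$ in the second. The first computation shows that $\pi_Be$ is an idempotent with $\bar y+\pi_Be=\pi_Be+\bar y=\pi_Be$. Thus in the second one $x=\pi_Be$ and $\langle x,\bar y\rangle=\{x,\bar y\}$. Lemma \ref{Ops}(b) gives $\varepsilon(x,\bar y)=\delta(x,\bar y)=x$, so the new state is $(B,x,x)$.
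\end{proof}

\subsection{The coherent system}

Consider another scheme on $C_Y$. Its states are the ultrafilters on $[C_Y]^{<\omega}$, the maps $\cl$ and $\inn_z$ are the identity, and $\out_z$ is induced by $F\mapsto F\cup\{z\}$. Let $\F$ be the value of $\Phi_{C_Y}$ at the principal ultrafilter on $\varnothing$. Clearly $\F$ is fine.

Call $\rho:C_Y\cap\theta\to C_Y\cap\theta$ \emph{regressive} if $\rho(\eta)\leq\eta$ for all $\eta$. Then
\begin{equation}\label{Regr}
\text{for each regressive $\rho$, the set $F\cap\theta$ is closed under $\rho$ for $\F$-a.e.\ $F$.}
\end{equation}
This follows by induction along the main nodes, because when $\eta$ is added each earlier node already belongs to almost every $F$.

For $\ell\in\Lev_Y$ and finite $F\subseteq C_Y$, let $\rec_{\ell,F}$ be the endomorphism of $W_Y$ that adds to the signal of $w$ the entries $((\ell,z),k)$, for all $z\in F$ and all letters $k$ of $w$. Define
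\[\Lay_\ell(p)=\St\Big(\lim_{F\to\F}\rec_{\ell,F}(p)\Big).\]
Our last scheme is on $\Lambda_Y$. Its space of states is $\beta W_Y$ and $\cl=\St$. Its maps are $\inn_\nu=\inn_\nu^{\tau_Y}$ and $\out_\nu=\out_\nu^{\tau_Y}$, where $\inn^0_\nu$ and $\out^0_\nu$ are the identity,
\[\inn_\nu^{\gamma+1}=\inn_\nu^\gamma\circ\Lay_{(\nu,\gamma,-)},\qquad\out_\nu^{\gamma+1}=\Lay_{(\nu,\gamma,+)}\circ\out_\nu^\gamma,\]
and for limit $\gamma$, $\inn_\nu^\gamma(p)=\St(\lim_{n\to\U}\inn_\nu^{\gamma[n]}(p))$, likewise for $\out_\nu^\gamma$. The maps $\Lay_\ell$ are thus applied in the increasing order of the levels. Finally, put
\[p_0=\lim_{F\to\F}\lim_{k\to\U}\big((\{*\}\cup F)\times\{k\},\,0\big),\qquad p_Y=\Phi_{\Lambda_Y}(\St(p_0)),\qquad e_Y=\sigma(p_Y).\]

\begin{theorem}\label{System}
\begin{enumerate}[(a)]
\item $e_Y$ is idempotent and $r+e_Y=e_Y$.
\item If $Y\subseteq Y'$ and the condition used for $Y'$ extends the one used for $Y$, then $p_{Y'}$ restricts to $p_Y$ and $e_{Y'}$ restricts to $e_Y$.
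\item Suppose that $\tau_Y=\tau_{Y'}$, and that $h:J_Y\to J_{Y'}$ is induced by equivalences $\Lambda_Y\to\Lambda_{Y'}$ and $C_Y\to C_{Y'}$. If $h$ carries the condition used for $Y$ to the one used for $Y'$, then it carries $e_Y$ to $e_{Y'}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) holds by Lemma \ref{StLem}(a). For (c), note that the rows enter the definition only through their operators.

(b) By Lemmas \ref{RowFacts}(a), \ref{Closed}(b) and \ref{StLem}(b),(c), restriction carries $\F$, $p_0$ and $\St$ for $Y'$ to the same objects for $Y$. So it commutes with $\Lay_\ell$ for $\ell\in\Lev_Y$. It turns any other $\Lay_\ell$ into $\St$, which is the identity on stable states. By induction on $\gamma\geq\tau_Y$, it turns $\inn^\gamma_\nu$ and $\out_\nu^\gamma$ into $\inn_\nu^{\tau_Y}$ and $\out_\nu^{\tau_Y}$ for $\nu\in\Lambda_Y$. The other nodes become trivial. Apply Lemmas \ref{RowFacts}(a) and \ref{Closed}(b) once more.
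\end{proof}

In $V^{\Q}$ the generic provides a condition on each $J_Y$. No countable sets are added, so ultrafilters on countable sets remain ultrafilters, and the $e_Y$ with their restrictions form a coherent system. \emph{From now on, $\B$ is the algebra of this system.} It is ccc by Lemma \ref{ccc}. We say that a $\B_{J_Y}$-name has support $Y$.

\subsection{The generic patterns}

An \emph{exhaustion} of $J_Y$ is an increasing sequence $\langle I_k\rangle_{k<\omega}$ of finite sets with union $J_Y$. Call $q\in\beta W_Y$ \emph{tidy} if, for each $n<\omega$, $i\in J_Y$ and exhaustion $\langle I_k\rangle$, almost every $w$ satisfies:
\begin{enumerate}[(i)]
\item all positions in the signal are letters, and they are larger than $n$;
\item the noise has no entry with coordinate $i$;
\item for each letter $k$, the coordinates of the signal at position $k$ lie in $I_k$, and those of the noise at position $k$ lie outside $I_k$.
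\end{enumerate}
If $q,q'$ are tidy then, for $q$-a.e.\ $w$ and $q'$-a.e.\ $t$, the signal of $t$ lies beyond all positions of $w$, and $t$ has no entry in $I_k\times\{k\}$ for any letter $k$ of $w$. So the tidy ultrafilters form a closed subsemigroup. It contains $0$, $r$ and $p_0$, and it is invariant under all $\pi_B$ and $\rec_{\ell,F}$. Hence all members of $\beta W_Y$ in the computation of $p_Y$ are tidy. By Lemma \ref{StLem}(a) and induction, $p_Y$-a.e.\ $w$ has a $z$-letter, for each $z\in C_Y$.

The \emph{pattern} of $w$ at a letter $k$ is the family of sets
\[F_\ell=\{z:((\ell,z),k)\text{ is in the signal of }w\}\qquad(\ell\in\Lev_Y).\]
Let $p$ be tidy. If for $p$-a.e.\ $w$ all patterns of $w$ lie in a given set, then the same holds for $\St(p)$, because the tidy ultrafilters with this property form a closed subsemigroup. By induction along the computation, using fineness and \eqref{Regr}, we get the following. For given $z\in C_Y$ and regressive $\rho$, each state of the last scheme concentrates on those $w$ all of whose patterns satisfy:
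\begin{enumerate}[(P1)]
\item each non-empty $F_\ell$ contains $z$, and $F_\ell\cap\theta$ is closed under $\rho$;
\item if $\ell'<\ell$ and $F_{\ell'}\neq\varnothing$, then $F_\ell\subseteq F_{\ell'}$.
\end{enumerate}
For the final state $p_Y$ and any given $\ell\in\Lev_Y$, we can add
\begin{enumerate}[(P3)]
\item[(P3)] $F_\ell\neq\varnothing$.
\end{enumerate}

By tidiness, the sets $\{s:(i,k)\in s\}$ are harmonic. Let $x_i$ be the name with $[\![k\in x_i]\!]=\{s:(i,k)\in s\}$, and put $K=x_*$. The sets $K$ and $x_z$, for columns $z$, are forced to be infinite. Fix an exhaustion for each support $Y$ and define in the extension, for $m\in K$ and $\ell\in\Lev_Y$,
\[F^Y_\ell(m)=\{z:(\ell,z)\in I_m\text{ and }m\in x_{(\ell,z)}\}.\]
We call this family the \emph{$Y$-pattern at $m$}. It depends on finitely many entries, so it can also be evaluated at any $s\in\Gamma_{J_Y}$. For fixed $s$ and almost every $w$ with respect to a tidy ultrafilter, the $Y$-pattern of $s+\sigma(w)$ at any letter of $w$ is the pattern of $w$ at that letter.

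\begin{lemma}\label{Patt}
Fix $Y\subseteq Y'$, and $z,\rho,\ell$ as above. It is forced that, for all but finitely many $m\in K$, the $Y$-pattern at $m$ satisfies \textup{(P1)--(P3)} and is the restriction of the $Y'$-pattern at $m$.
\end{lemma}
\begin{proof}
Given $s\in\Gamma_{J_{Y'}}$, let $O$ be the set of $s'$ at which the conclusion holds for all $m\in K(s')$ beyond the positions of $s$. It contains $s$, and it is open by the preceding discussion. By Lemma \ref{Harm}(b), $\widetilde O$ forces the conclusion. It is compatible with every condition containing $s$.
\end{proof}

\section{Preservation theorems}\label{SecPres}

The purpose of $\St$ is to produce an idempotent while preserving the following property. Fix a main node $z\in C_Y$. Let $B_z$ be the set of nodes of $C_Y$ below $z$, and write $\pi=\pi_{B_z}$. Let $H$ be an ultrafilter on $W_Y\times\omega$. Say that $q\in\beta W_Y$ is \emph{$H$-uniform} if the first marginal of $H$ is $\pi q$ and, for every $A\in H$,
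\[\forall^qw\quad(\pi w,k)\in A\ \text{ for all $z$-letters $k$ of $w$}.\]
Endomorphisms of $W_Y$ act on $H$ through the first component. We write $u+H+y$ for $\lim_{a\to u}\lim_{(w,k)\to H}\lim_{t\to y}(a+w+t,k)$.

\begin{lemma}\label{Unif}
Let $p$ be $H$-uniform, and let $(B_z,u,y)$ be the state to which $\out_z$ is applied in the computation of $\St(p)$. Then $\St(p)$ is $H'$-uniform for $H'=u+H+y$. Moreover, $y=\pi\St(p)$ and $y+H'=H'=H'+y$.
\end{lemma}
\begin{proof}
The last two equations follow from \eqref{Stable}, and so does the fact that the first marginal of $H'$ is $y$. Let $S$ be the set of $H'$-uniform ultrafilters, and $S^-=\{q:q+y\in S\}$. Both sets are closed. We have $y\in S$, as $y=\pi y$ has no $z$-letters, and $S\subseteq S^-$, as $H'+y=H'$.

We check that $S^-+S\subseteq S$. Let $q\in S^-$ and $q'\in S$. Then $\pi(q+q')=\pi q+y=y$. A $z$-letter of a sum $w+t$ is a $z$-letter of $w$ or of $t$. Those of $w$ satisfy the requirement because $\pi q'=y$ and $q+y\in S$. Those of $t$ satisfy it because $\pi q+H'=\pi q+y+H'=H'$. It follows that $S$ and $S^-$ are semigroups.

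By \eqref{Stable}, $r_B$ and $u+\pi_Bp$ are in $S^-$ for all $B\supseteq B_z$. Consider the closed set of states $(B_1,u_1,y_1)$ such that
\[B_1\supseteq B_z,\qquad y_1\in S,\qquad u_1+\pi_Bp\in S^-\ \text{ for all }B\supseteq B_z.\]
It contains $(B_z,u,y)$. It is invariant under $\cl$. Indeed, $r_{B_1}+y_1\in S$, so $\bar y\in S$ and $\bar u+\pi_Bp\in S^-$ for all $B\supseteq B_z$, and hence $\varepsilon(x,\bar y)$ and $\delta(x,\bar y)$ lie in $S^-+\bar y\subseteq S$. By induction along the main nodes from $z$ on, the final state lies in this set.
\end{proof}

The ultrafilter $p_0$ is uniform, since its typical element has only one letter. The maps $\rec_{\ell,F}$ preserve uniformity, and a limit of $H_i$-uniform ultrafilters is uniform for the limit of the $H_i$. By Lemma \ref{Unif}, every stable state $p$ in the computation of $p_Y$ is $H$-uniform for some $H$ with $\pi p+H=H$.

\begin{theorem}\label{Unsplit}
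Let $p_Y$ be $H$-uniform with $\pi p_Y+H=H$. Let $Z$ be a $\B_J$-name for a subset of $\omega$, where $J\subseteq J_Y$ and $J\cap C\subseteq B_z$. Then it is forced that $Z$ does not split $x_z$. If $\forall^H(w,k)\ \big(k\in Z(s+\sigma w)\big)$ for every $s$, then $x_z\subseteq^*Z$ is forced.
\end{theorem}
\begin{proof}
Let $v(s)$ be the truth value of $\forall^H(w,k)\ (k\in Z(s+\sigma w))$. As $\pi p_Y+H=H$, we have $v(s+t)=v(s)$ for $e_Y$-a.e.\ $t$. Given $s$, let $O$ be the set of $s'$ such that $v(s')=v(s)$ and, whenever $(z,k)\in s'\smallsetminus s$, the truth value of $k\in Z(s')$ is $v(s)$. Then $s\in O$. The set $O$ is open: on passing from $s'$ to $s'+\sigma w$, the old numbers $k$ are taken care of by harmonicity, and the new ones by uniformity. By Lemma \ref{Harm}(b), $\widetilde O$ forces $x_z\subseteq^*Z$ if $v(s)$ is true, and $x_z\subseteq^*\omega\smallsetminus Z$ otherwise.
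\end{proof}

We turn to unboundedness. Let $\nu$ be the last node of $\Lambda_Y$. Say that a level $\ell$ \emph{caps} $Y$ if $\ell=(\nu,\tau_Y,+)$, or $\ell=(\alpha,0,+)$ for a main node $\alpha>\nu$. Let $Y'$ be obtained from $Y$ by adding the type $\tau_Y$ or the node $\alpha$, respectively. The proof of Theorem \ref{System}(b) shows that the restriction of $p_{Y'}$ to $J'=J_Y\cup(\{\ell\}\times C_Y)$ has the form
\begin{equation}\label{Cap}
\Lay_\ell(p)=u+\lim_{F\to\F}\rec_{\ell,F}(p)+\Lay_\ell(p).
\end{equation}
Here $p$ is computed like $p_Y$, but with noise on $J'$. So it restricts to $p_Y$, and its signal does not use the level $\ell$.

\begin{theorem}\label{Slow}
Suppose that $\ell$ caps $Y$. Let $Z$ and $Z_z$ ($z\in C_Y$) be names with support $Y$, such that $Z$ is forced to be an infinite subset of $K$ and each $Z_z$ to be a cofinite subset of $Z$. Then it is forced that there are infinitely many $m\in Z$ with $m\in Z_z$ for all $z\in F^{Y'}_\ell(m)$.
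\end{theorem}
\begin{proof}
It suffices to work in $\B_{J'}$. Let $s\in O\in\B_{J'}$ and $n<\omega$. By \eqref{Cap} and harmonicity, there are $a$ and $F$ such that $s_w=s+\sigma(a+\rec_{\ell,F}(w))\in O$ for $p$-a.e.\ $w$. Let $Z'=Z\cap\bigcap_{z\in F}Z_z$. By \eqref{Inf}, for a.e.\ $w$ there is $m\in Z'(s_w)$ beyond $n$ and beyond the positions of $s$ and $a$. This $m$ is a letter of $w$, and $F_\ell^{Y'}(m)$ evaluated at $s_w$ is $F$. So $O$ meets the Boolean value of ``$m\in Z'$ and $F_\ell^{Y'}(m)=F$''.
\end{proof}

\begin{theorem}\label{bsd}
$\B$ forces $\bfrak=\mu$ and $\sfrak=\dfrak=\theta$.
\end{theorem}
\begin{proof}
The supports of fewer than $\theta$ names have all their columns below a single $z<\theta$. So $\sfrak\geq\theta$ by Theorem \ref{Unsplit}.

For $\alpha<\mu$ let $\ell_\alpha=(\alpha,0,+)$, and let $D_\alpha(m)=F^Y_{\ell_\alpha}(m)\cap\omega$ for some $Y$ with $\alpha\in\Lambda_Y$. By Lemma \ref{Patt}, changing $Y$ affects only finitely many $m$, and each $n$ belongs to $D_\alpha(m)$ for almost all $m\in K$. Let $n_\alpha(m)=\min(\omega\smallsetminus D_\alpha(m))$. This function tends to infinity on $K$, so we can define
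\[c_\alpha(n)=\sup\{m\in K:n_\alpha(m)\leq n\}<\omega.\]
Let $f$ be a name for an increasing function, with support $Y$. Let $\alpha$ lie above $\Lambda_Y$ and let $z<\theta$ lie above $C_Y$.

Apply Theorem \ref{Slow} with $Z=K$, with $Z_n=\{m\in K:m>f(n+1)\}$ for $n<\omega$, and with $K$ for the other columns. We get infinitely many $m\in K$ with $f(n_\alpha(m))<m\leq c_\alpha(n_\alpha(m))$. Hence $\{c_\alpha:\alpha<\mu\}$ is unbounded and $\bfrak\leq\mu$.

Next we show that $x_z\subseteq^*Z$ for $Z=\{k\in K:f(n_\alpha(k))<k\}$. Add $z$ to $C_Y$, cap the resulting support by $\ell_\alpha$, and consider \eqref{Cap}. The state $p$ is $H_0$-uniform with $\pi p+H_0=H_0$. By Lemma \ref{Unif}, $\Lay_{\ell_\alpha}(p)$ is uniform for
\[H=u'+\lim_{F\to\F}\rec_{\ell_\alpha,F}(\pi p+H_0)+y,\]
for some $u'$ and $y=\pi\Lay_{\ell_\alpha}(p)$. So a typical pair for $H$ is $(a+\rec_{\ell_\alpha,F}(w_1+w_2)+t,\,k)$, where $a$, $F$, $w_1$, $(w_2,k)$ and $t$ are chosen in this order. The restrictions of $\sigma w_1$, $\sigma w_2$ and $\sigma t$ to the original $J_Y$ are distributed according to $e_Y$.

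Fix $s$, $a$ and $F$, and let $n=\min(\omega\smallsetminus F)$. By Lemma \ref{Harm}(c), a.e.\ $s+\sigma(a+w_1)$ lies in a member of $\B_{J_Y}$ that decides $f(n)$. Almost all $w_2$ and $t$ keep us inside this harmonic set, and a.e.\ $k$ exceeds the decided value. By uniformity and tidiness, at the resulting point $k\in K$ and $D_\alpha(k)=F\cap\omega$. So Theorem \ref{Unsplit} gives $x_z\subseteq^*Z$.

Let $d_{\alpha,z}(n)$ be the least $k\in x_z$ above $\max\{n,c_\alpha(n)\}$. For large $n$, this $k$ is in $Z$ and $n_\alpha(k)>n$, so $f(n)<k$. Thus $d_{\alpha,z}$ dominates every function with a support below $\alpha$ and $z$. As $\mu\leq\theta$ are regular, this gives $\bfrak\geq\mu$ and $\dfrak\leq\theta$. Finally, $\sfrak\leq\dfrak$.
\end{proof}

\section{A mad family of size $\lambda$}\label{SecMad}

In this section we assume $\lambda\leq\theta$, so that the ordinals below $\lambda$ are main nodes of $C$. By Theorem \ref{Kur} and GCH there is a cofinal Kurepa family $\{N_\eta:\eta<\lambda\}$ on $\omega\cup\Lev$. It keeps this property in $V^{\Q}$. For countable $X\subseteq\omega\cup\Lev$ and $\eta<\lambda$, let $\rho_X(\eta)$ be the least $\eta'$ with $N_{\eta'}\cap X=N_\eta\cap X$. Let $X^+$ be the countable set of these values, and extend $\rho_X$ by the identity on $\theta\smallsetminus\lambda$. Note that $X\subseteq X'$ implies $X^+\subseteq X'^+$, and that $X\subseteq N_\eta$ for some $\eta\in X^+$.

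\subsection{Runs}

Let $\ell_0=(0,0,+)$. Given a pattern $\langle F_\ell\rangle$ and $n<\omega$, the \emph{run from $n$} is the following finite process. It maintains a \emph{stage} $(T,\eta)$, initially $(\{n\},n)$. It goes in increasing order through the levels $\ell>\ell_0$ with $F_\ell\neq\varnothing$. Let $\ell'$ be the previous such level, or $\ell_0$ at the first step.
\begin{itemize}
\item If $\eta\in F_\ell$, the stage does not change.
\item If $\eta\notin F_\ell$ and $\ell',\ell$ are in the same tower, replace $T$ by $T\cup\{\ell',\ell\}$. Then replace $\eta$ by the least $\eta'\in F_\ell\cap\lambda$ with $T\subseteq N_{\eta'}$.
\item If $\eta\notin F_\ell$, and either the towers are different or there is no such $\eta'$, the run \emph{fails} and stops.
\end{itemize}
The run \emph{visits} $\eta$ if some stage has the form $(T,\eta)$.

Fix $d:\omega\to\omega$ such that $d(i)\leq i$ and each number has infinitely many preimages. In the extension, the \emph{$Y$-run at $m\in K$} is the run from $d(|K\cap m|)$ on the $Y$-pattern at $m$. Say that $Y$ \emph{covers} $X$ if $X\cap\Lev\subseteq\Lev_Y$ and $X^+\subseteq C_Y$.

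\begin{lemma}\label{RunCoh}
If $Y$ covers $X$ and $Y\subseteq Y'$ then, for all but finitely many $m\in K$, the $Y$-run and the $Y'$-run at $m$ have the same stages $(T,\eta)$ with $T\subseteq X$.
\end{lemma}
\begin{proof}
By Lemma \ref{Patt}, we may assume that the $Y$-pattern is the restriction of the $Y'$-pattern, and that the latter satisfies (P2), and (P1) for $z=0$ and $\rho=\rho_X$. Both runs start at the same stage. Suppose that they share a stage $(T,\eta)$. By (P2), each of them next acts at the least level $\ell>\ell_0$ of its pattern with $\eta\notin F_\ell\neq\varnothing$.

Suppose that one of the runs passes to a stage $(T\cup\{\ell',\ell\},\eta')$ with $T\cup\{\ell',\ell\}\subseteq X$. Then $\ell',\ell\in\Lev_Y$ lie in the same tower, so all levels between them are in $\Lev_Y$. Hence they are consecutive in both patterns, and by (P2) the other run also acts at $\ell$. As $F^{Y'}_\ell(m)\cap\theta$ is closed under $\rho_X$, the least suitable ordinal in it belongs to $X^+\subseteq C_Y$. So both runs choose $\eta'$.
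\end{proof}

For $\eta<\lambda$ fix a support $Y(\eta)$ that covers $N_\eta\cup\omega$, and let
\[A_\eta=\{m\in K:\text{the $Y(\eta)$-run at $m$ visits }\eta\}.\]
Any stage $(T,\eta)$ has $T\subseteq N_\eta\cup\omega$. So, by Lemma \ref{RunCoh}, enlarging $Y(\eta)$ changes $A_\eta$ only by a finite set.

\begin{lemma}\label{AD}
The sets $A_\eta$ ($\eta<\lambda$) have pairwise finite intersections, and $A_n$ is infinite for $n<\omega$.
\end{lemma}
\begin{proof}
Given $\eta\neq\eta'$, use a common support that contains them as columns. For almost all $m$, both belong to every non-empty set in the pattern at $m$. So a run that visits one of them never changes its stage again. The second assertion follows from the choice of $d$.
\end{proof}

\subsection{Runs that do not fail}

For maximality we must show that any infinite subset of $K$ has many points whose run gets across the boundaries between towers. The idea is to add one more type to the support. This puts two new adjacent levels at each boundary, and the name of the given set cannot tell them apart.

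\begin{lemma}\label{Path}
Let $p$ be tidy and $A\in\St(p)$, and let $\varphi(w)$ be a letter of $w$ for each $w\in A$. Then there are $a\in W_Y$, $B\subseteq C_Y$ and a tidy $v$ such that, for $p$-a.e.\ $w$ and $v$-a.e.\ $t$, the element $w^*=a+\pi_Bw+t$ is in $A$ and $\varphi(w^*)$ is a letter of $w$. Moreover, $w^*$ and $w$ have the same pattern at this letter.
\end{lemma}
\begin{proof}
The last sentence follows from tidiness. Consider the set of all tidy $q$ that satisfy the statement in place of $\St(p)$, for all $A$ and $\varphi$. It is closed. It contains each $\pi_Bp$, and it contains $0$ and each $\pi_Br$ vacuously. By Lemma \ref{StLem}(a), it is enough to show that it is a semigroup. Let $q_1,q_2$ belong to it, and let $A\in q_1+q_2$.

If $\varphi(w_1+w_2)$ is a.e.\ a letter of $w_2$, fix a typical $w_1$, apply the statement for $q_2$ to the translates of $A$ and $\varphi$ by $w_1$, and add $w_1$ to $a$. Otherwise it is a.e.\ a letter of $w_1$. As $w_1$ has finitely many letters, for $q_1$-a.e.\ $w_1$ there is a letter $\varphi_1(w_1)$ such that $w_1+w_2\in A$ and $\varphi(w_1+w_2)=\varphi_1(w_1)$ for $q_2$-a.e.\ $w_2$. Apply the statement for $q_1$ to $\varphi_1$ and the set of these $w_1$, and replace $v$ by $v+q_2$.
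\end{proof}

\begin{lemma}\label{Twins}
Let $p=\St(p)$ be tidy, and let $g,g'$ be distinct levels not used by its signal. Let $\varphi(w)<\omega$ and $S(w)\subseteq\lambda$ be functions that do not depend on the signal entries of $w$ at $g$ and $g'$, and assume that $\varphi(w)$ is $p$-a.e.\ a letter of $w$. Then, for $\Lay_{g'}\Lay_g(p)$-a.e.\ $w$, the pattern of $w$ at $\varphi(w)$ satisfies
\[\min(F_g\cap S(w))=\min(F_{g'}\cap S(w)),\qquad\text{where }\min\varnothing=\lambda.\]
\end{lemma}
\begin{proof}
Add signal coordinates for an auxiliary level $g''$, on which $\varphi$ and $S$ do not depend either. Write $m_\ell=\min(F_\ell\cap S(w))$. By Lemma \ref{StLem}(b),(d), erasing the signal entries of one of the three levels removes the corresponding factor from a composition of $\Lay_g,\Lay_{g'},\Lay_{g''}$ applied to $p$. Likewise, renaming these levels in the signal renames the factors. Neither operation affects $\varphi$ or $S$.

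By fineness, $F_{g'}\subseteq F_g$ a.e. So a counterexample is a pair $(\varphi,S)$ with $m_g<m_{g'}$ a.e. Choose one for which the least ordinal $\beta$ with $m_g<\beta$, $\Lay_g(p)$-a.e., is as small as possible. By erasing and renaming,
\[m_g<m_{g'}<m_{g''}<\beta\qquad\Lay_{g''}(q)\text{-a.e., where }q=\Lay_{g'}\Lay_g(p).\]
Apply Lemma \ref{Path} to $\lim_{F}\rec_{g'',F}(q)$ and this set, and fix a typical $F$. For $w^*=a+\pi_B\rec_{g'',F}(w)+t$, let $\varphi'(w)$ and $S'(w)$ be the limits of $\varphi(w^*)$ and $S(w^*)$ as $t\to v$. The second limit is taken in $2^\lambda$, and we put $\varphi'(w)=0$ when the first is infinite. These functions do not depend on the signal entries at the three levels. For $q$-a.e.\ $w$, $\varphi'(w)$ is a letter of $w$, and the minima computed from $\varphi'$ and $S'$ satisfy
\[m_g<m_{g'}<\min(F\cap S'(w))<\beta.\]
As $F$ is finite, the third term is a.e.\ equal to a constant $\beta'<\beta$. So $(\varphi',S')$ is a counterexample. Erasing $g$ and renaming $g'$ shows that $m_g<\beta'$ holds $\Lay_g(p)$-a.e.\ for this counterexample. This contradicts the choice of $\beta$.
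\end{proof}

For a support $Y$ and $j=1,2$, write $Y_j=(\Lambda_Y,C_Y,\tau_Y+j)$.

\begin{lemma}\label{NoFail}
Let $Z$ be a name with support $Y$ for an infinite subset of $K$, and assume that $Y_1$ covers $\omega\cup\Lev_{Y_1}$. Then it is forced that, for infinitely many $m\in Z$, the $Y_1$-run at $m$ does not fail.
\end{lemma}
\begin{proof}
Let $\tau=\tau_Y$ and work in $W_{Y_1}$. A \emph{selection} for $q$ is a pair of functions $\varphi(w),n(w)$ that do not depend on the signal entries at levels of type $\tau$, such that $q$-a.e.\ $\varphi(w)$ is a letter of $w$ and $n(w)\leq\varphi(w)$. Its \emph{outcome} at $w$ consists of $n(w)$ and the pattern of $w$ at $\varphi(w)$.

Fix a set of outcomes, and consider the property of a tidy $q$ that every selection for $q$ has its outcome in this set a.e. This property passes to limits. It also passes from $p$ to $\St(p)$. Indeed, given a selection that violates it for $\St(p)$, apply Lemma \ref{Path}. The limits of $\varphi(w^*)$ and $n(w^*)$ as $t\to v$ form a selection that violates it for $p$.

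Call $q$ \emph{safe} if, for every selection, the run on the outcome a.e.\ does not fail. We show by induction that all states in the computation of $p_{Y_1}$ along $\Lambda_Y$ are safe. This is trivial for $\St(p_0)$, and limits and $\St$ have just been dealt with. Consider $\Lay_\ell(p)$ with $p$ safe. A selection for $\rec_{\ell,F}(p)$, composed with $\rec_{\ell,F}$, is a selection for $p$. So, for any selection for $\Lay_\ell(p)$, the run a.e.\ does not fail before the level $\ell$. By (P1), $F_\ell$ a.e.\ contains an $\eta$ with $\omega\cup\Lev_{Y_1}\subseteq N_\eta$. Thus a failure at $\ell$ is only possible at a change of tower, that is, when $\ell=(\nu,\tau,-)$ with $\nu\neq0$.

In that case $p$ is a value of some $\out_{\nu'}$. So $p=\Lay_g(p')$, where $g=(\nu',\tau,+)$ and $p'$ is stable. Let $(T,\eta)$ be the stage with which the run reaches $g$, and let $\ell'$ be the preceding level. These do not depend on the signal entries at $g$ and $\ell$. Apply Lemma \ref{Twins} with $g'=\ell$, once to $S=\{\eta\}$ and once to $S=\{\eta':T\cup\{\ell',g\}\subseteq N_{\eta'}\}$. Whether or not the stage changes at $g$, we find that the ordinal with which the run leaves $g$ is a.e.\ in $F_\ell$. So the run does not fail at $\ell$.

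Now let $s\in O\in\B_{J_{Y_1}}$. Put $\varphi(w)=\sup Z(s+\sigma w)$, which is finite since $Z(s')\subseteq K(s')$ for all $s'$, and put $n(w)=d(|K(s+\sigma w)\cap\varphi(w)|)$. By \eqref{Inf}, this is a selection for $p_{Y_1}$, and $\varphi$ a.e.\ exceeds any given number. By safety, for a.e.\ $w$ the point $s+\sigma w\in O$ belongs to the Boolean value of ``$m\in Z$ and the $Y_1$-run at $m$ does not fail'', where $m=\varphi(w)$.
\end{proof}

\begin{theorem}\label{Mad}
If $\lambda\leq\theta$, then $\B$ forces that the infinite sets among the $A_\eta$ form a mad family on $K$. In particular, it forces $\afrak\leq\lambda$.
\end{theorem}
\begin{proof}
By Lemma \ref{AD}, only maximality remains. Let $Z$ be a name with support $Y$ for an infinite subset of $K$. Enlarge $C_Y$ so that $Y_2$ covers $X=\omega\cup\Lev_{Y_2}$. Then $Y_1$ covers $\omega\cup\Lev_{Y_1}$. Work in the extension. By Lemma \ref{RunCoh}, for almost all $m$ each stage of the $Y_1$-run at $m$ is a stage of the $Y_2$-run. The same holds for $Y_2$ and any fixed larger support. So it suffices to find an $\eta$ that is visited by the $Y_2$-run at infinitely many $m\in Z$.

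By Lemma \ref{NoFail}, the set $Z'$ of those $m\in Z$ whose $Y_1$-run does not fail is infinite. For $m\in Z'$, let $(T_m,\eta_m)$ be the last stage of this run. If $\eta_m$ is constant on an infinite set we are done, so assume that $m\mapsto\eta_m$ is finite-to-one.

Let $\nu$ be the last node of $\Lambda_Y$, and put $\ell'=(\nu,\tau_Y,+)$ and $\ell=(\nu,\tau_Y+1,+)$. Then $\ell'$ is the last level of $Y_1$, and $\ell$ caps $Y_1$. Let $\eta$ be the least member of $X^+$ such that
\[Z''=\{m\in Z':T_m\cup\{\ell',\ell\}\subseteq N_\eta\}\]
is infinite. For $z\in C_Y$, let $Z_z$ be the set of $m\in Z''$ such that $\eta_m\neq z$ and, in case $z\in X^+\cap\eta$, also $T_m\cup\{\ell',\ell\}\not\subseteq N_z$. Each $Z_z$ is cofinite in $Z''$, and all these objects belong to the extension by $\B_{J_{Y_1}}$. By Theorem \ref{Slow}, infinitely many $m\in Z''$ lie in $Z_z$ for all $z\in F^{Y_2}_\ell(m)$.

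Take a large such $m$, and use Lemma \ref{Patt}. The $Y_2$-run at $m$ reaches the stage $(T_m,\eta_m)$. As $\eta_m\in F^{Y_2}_{\ell'}(m)\smallsetminus F^{Y_2}_\ell(m)$, it next acts at $\ell$. There it chooses the least $z\in F_\ell^{Y_2}(m)\cap\lambda$ with $T_m\cup\{\ell',\ell\}\subseteq N_z$. By (P1), $\eta$ is a candidate and the least candidate is in $X^+$. By the choice of $m$, it is not below $\eta$. So the run visits $\eta$.
\end{proof}

\section{Proof of the main result}\label{SecMain}

\begin{theorem}\label{NoSmall}
$\Q*\B$ forces that there is no mad family of size $\kappa$ with $\mu\leq\kappa<\lambda$.
\end{theorem}
\begin{proof}
Work in the ground model. Suppose that $q^0\in\Q$ forces that $O\in\B$ forces $\langle Z_\beta\rangle_{\beta<\kappa}$ to be a sequence of infinite, pairwise almost disjoint sets. As $\Q$ is $\sigma$-closed, we may assume that $q^0$ decides $O$ as a subset of $\Gamma_J$, where $J$ is the domain of $q^0$. We find an extension of $q^0$ and a $\B$-name that witnesses non-maximality below $O$.

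For each $\beta$, there are densely many $q\leq q^0$ whose domain is $J_Y$ for a support $Y$, and which decide the $\B$-name $Z_\beta$ as a sequence of subsets of $\Gamma_{J_Y}$. Fix a maximal antichain $\mathcal A_\beta$ below $q^0$ consisting of such conditions. By the $\aleph_3$-cc, the set $X$ of all nodes in the corresponding supports, for all $\beta<\kappa$, has size $<\lambda$.

Pick a member of $\mathcal A_\beta$ for each $\beta<\aleph_3$. Up to isomorphism of rows, there are only $\aleph_2$ possibilities for the support together with the condition and the name that it decides. So $\aleph_3$ many of them are isomorphic, with the same bound $\tau$ on the types. Fix such isomorphisms, and colour each pair by the order relations between the nodes of its two supports. There are $\aleph_1$ colours. By the Erd\H{o}s--Rado theorem $\aleph_3\to(\aleph_2)^2_{\aleph_1}$, we obtain distinct $\beta_i$ and conditions $q_i\in\mathcal A_{\beta_i}$ ($i<\omega_1$), with supports $Y_i$ and decided names $Z^i$, such that the isomorphisms $f_i:Y_0\to Y_i$ satisfy the hypothesis of Lemma \ref{Aver} in both $\Lambda$ and $C$.

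Apply that lemma to $X$ in both templates. Let $f$ be the induced injection of $J_{Y_0}$ into $I$, and put $q^*=f(q_0)$ and $Z^*=f(Z^0)$. Nodes common to all the $Y_i$ do not move, so $f$ and the $f_i$ fix the domain of $q^0$. In particular $q^*\leq q^0$.

Let $\beta<\kappa$ and $q\leq q^*$. Strengthen $q$ so that it extends some $q'\in\mathcal A_\beta$. Enlarge the support of $q'$ to a support $Y^+$ as in Lemma \ref{Aver}, with $\tau_{Y^+}\geq\tau$. Choose $i$ large enough for both templates, with $\beta_i\neq\beta$. The two equivalences induce a bijection
\[h:J_{Y^+\cup Y_i}\to J_{Y^+\cup f[Y_0]},\]
where both supports have the type bound $\tau_{Y^+}$. Strengthen $q$ so that its domain contains the range of $h$. Let $\bar q$ be the pullback under $h$ of the restriction of $q$ to this range.

As $h$ is the identity on $J_{Y^+}$ and carries $q_i$ to $q^*$, the condition $\bar q$ extends both $q'$ and $q_i$. The algebra $\B_{J_{Y^+\cup Y_i}}$ is computed from $\bar q$ in the ground model, and $\bar q$ forces it to be a regular subalgebra of $\B$. Hence, in this algebra, $O$ forces that $Z^i$ is infinite and almost disjoint from the name that $q'$ decides for $Z_\beta$. By Theorem \ref{System}(c), $h$ induces an isomorphism of this algebra onto the algebra on the range of $h$ computed from $q$. The isomorphism fixes $O$ and the name for $Z_\beta$, and it sends $Z^i$ to $Z^*$.

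So $q$ forces that $O$ forces $Z^*$ to be infinite and almost disjoint from $Z_\beta$. By density, $q^*$ forces this for every $\beta<\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The poset $\Q$ is as required by Lemma \ref{Prep}, and $\B$ is ccc by Lemma \ref{ccc} and Theorem \ref{System}(a). Theorem \ref{bsd} gives $\bfrak=\mu$ and $\sfrak=\dfrak=\theta$. Theorem \ref{NoSmall} and $\bfrak\leq\afrak$ give $\afrak\geq\lambda$.

Let $\chi=\max\{\lambda,\theta\}=|I|$. In $V^{\Q}$ we have $\chi^{\aleph_0}=\chi$ and $|\B|\leq\chi$, so $\cfrak\leq\chi$ in the final model. Equality holds because $\afrak,\sfrak\leq\cfrak$. If $\lambda>\theta$ then $\afrak\leq\cfrak=\lambda$. If $\lambda\leq\theta$ then $\afrak\leq\lambda$ by Theorem \ref{Mad}.
\end{proof}

\section{Questions}\label{SecQ}

The averages of Lemma \ref{Aver} are placed at cuts of cofinality $\omega_1$ below $\mu$, so our construction needs $\bfrak\geq\aleph_2$. Some restriction of this kind is necessary in Theorem \ref{Main}, whose conclusion includes $\dfrak=\theta$: Pelayo-G\'omez \cite{PG} has shown that $\dfrak=\aleph_1$ implies $\afrak=\aleph_1$. This does not rule out an extension of Corollary \ref{Cor}. The case $\bfrak=\afrak=\aleph_1$ is covered by \cite{BF}.

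\begin{question}
Does Corollary \ref{Cor} hold for $\mu=\aleph_1<\lambda$ and all regular uncountable $\lambda$ and $\theta$? In particular, is $\bfrak=\aleph_1<\afrak<\sfrak$ consistent?
\end{question}

The preparatory forcing and the Kurepa family serve different purposes. The first provides the homogeneous parameters $r$ and $\E$. The second is used only for the upper bound on $\afrak$.

\begin{question}
Assume GCH, and let $\aleph_2\leq\mu<\lambda<\theta$ be regular. Is there a ccc poset in the ground model that forces $\bfrak=\mu$, $\afrak=\lambda$ and $\sfrak=\theta$?
\end{question}

\end{document}
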